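\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\pr}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\artanh}{artanh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title[Kobayashi completeness and equivariant Szeg\H{o} kernels]
{Kobayashi completeness and equivariant Szeg\H{o} kernels for weakly pseudoconvex boundaries}
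\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a bounded pseudoconvex domain in $\C^{n+1}$ with smooth boundary $X$. We prove that $D$ is Kobayashi complete whenever $X$ is of finite type. For every $n\geq2$, we construct a circular domain of this kind, strongly pseudoconvex outside one orbit of the circle action, which is not Kobayashi complete. Along that orbit the weighted equivariant Szeg\H{o} projections of bounded CR functions tend to zero uniformly.
\end{abstract}

\maketitle \tableofcontents

\section{Introduction and statement of the main results}\label{s-intro}

Let $X$ be a compact pseudoconvex CR manifold of dimension $2n+1$, $n\geq1$, which bounds a domain $D\subset\C^{n+1}$. A basic use of Szeg\H{o} kernel asymptotics is to produce holomorphic functions which separate a boundary point from the interior. Suppose, for instance, that $D$ is a complete circular domain and that the circle action on $X$ is transversal. If $X$ is strongly pseudoconvex, the expansion of Herrmann, Hsiao and Li~\cite{HHL} shows that the weighted equivariant Szeg\H{o} kernel $S_{k,\tau}(x,x)$ (see \eqref{e-szego}) is uniformly comparable to $k^{n+1}$ when $\tau\geq0$, $\tau\not\equiv0$. The polynomials $S_{k,\tau}(\cdot,x)/S_{k,\tau}(x,x)$ are then uniformly bounded, equal $1$ at $x$, and tend to $0$ at each point of $D$. Bounded holomorphic functions are Lipschitz for the Kobayashi distance, so no Kobayashi Cauchy sequence can converge to $x$.

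It is a long-standing problem whether this last property survives without strong pseudoconvexity: \emph{is every smoothly bounded pseudoconvex domain Kobayashi complete?} (see~\cite{JP13}). Graham~\cite{Gr75} settled the strongly pseudoconvex case. Peak functions give a positive answer for domains of finite type in $\C^2$~\cite{BF78} and for $h$-extendible domains~\cite{DH94,Yu94}. To our knowledge, the problem has remained open for domains of finite type in $\C^3$, even with real analytic boundary. Kernel expansions at degenerate points are likewise available only in dimension three or under additional hypotheses; see~\cite{HS,Chi26}. On the negative side, there are incomplete pseudoconvex domains due to Rosay~\cite{Ro82}, Sibony (see~\cite{JP13}), and Jarnicki and Pflug~\cite{JP91}, but their boundaries are not smooth. We show here that the answer is yes for all domains of finite type, and no for general smooth domains in $\C^{n+1}$, $n\geq2$.

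Let us state the results; the terminology is recalled in Section~\ref{s-prelim}. The following is in force in the whole paper.

\begin{ass}\label{a-main}
$D=\set{\rho<0}\subset\C^{n+1}$ is a bounded pseudoconvex domain, where $\rho$ is a $C^\infty$ function with $d\rho\neq0$ on $X=\pr D$. We put $\delta=-\rho$ and rescale $\rho$ so that $\delta\leq e^{-2}$.
\end{ass}

For $q\in D$ and $v\in\C^{n+1}$, put
\[
\pr\rho_q(v)=\sum_j\frac{\pr\rho}{\pr z_j}(q)v_j,\qquad
\mathcal L_q(v)=\sum_{j,l}\frac{\pr^2\rho}{\pr z_j\pr\ol z_l}(q)v_j\ol v_l .
\]
Let $F_D$ be the Kobayashi metric and $d_D$ the Kobayashi distance of $D$. Our first main result is

\begin{theorem}\label{t-finite}
Let $x\in X$ be a point of finite D'Angelo type. There are a neighborhood $U$ of $x$ and a constant $c>0$ such that
\begin{equation}\label{e-finite}
F_D(q,v)\geq\frac{c}{\abs{\log\delta(q)}}
\left(\frac{\abs{\pr\rho_q(v)}}{\delta(q)}+\frac{\abs{\mathcal L_q(v)}^{1/2}}{\delta(q)^{1/2}}\right),
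\quad\forall q\in D\cap U,\ \forall v\in\C^{n+1},
\end{equation}
and no $d_D$-Cauchy sequence converges to $x$. If every point of $X$ is of finite type, then for each $q_0\in D$ there are $c,C>0$ with
\begin{equation}\label{e-dist}
d_D(q_0,q)\geq c\log\abs{\log\delta(q)}-C,\quad\forall q\in D,
\end{equation}
and $D$ is Kobayashi complete.
\end{theorem}

No group action is assumed in Theorem~\ref{t-finite}. By~\cite{DF78}, it applies to every bounded pseudoconvex domain with real analytic boundary. Up to the logarithm, \eqref{e-finite} expresses the Heisenberg scaling of the strongly pseudoconvex case: $\delta$ in the transversal direction and $\sqrt\delta$ in the directions where the Levi form is positive.

Without any condition on the type, the same method loses an arbitrarily small power of $\delta$. Bounds with a fixed exponent less than one were obtained by Fu~\cite{Fu09}.

\begin{theorem}\label{t-smooth}
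For every $a\in\,]0,1[$ there is a constant $c_a>0$ such that
\[
F_D(q,v)\geq c_a\,\delta(q)^{-a}\abs{\pr\rho_q(v)},\quad\forall q\in D,\ \forall v\in\C^{n+1}.
\]
\end{theorem}

This just fails to give completeness. Our second main result shows that the failure is real. A domain $D$ is called complete circular if $\lambda D\subset D$ for all $\lambda\in\C$ with $\abs\lambda\leq1$.

\begin{theorem}\label{t-example}
Let $n\geq2$. There are a bounded pseudoconvex complete circular domain $D\subset\C^{n+1}$ with $C^\infty$ boundary $X$, and a point $x_0\in X$, with the following properties. The circle action on $X$ is transversal, $X$ is strongly pseudoconvex outside the orbit of $x_0$, and the points $q_j=\exp(-2^{2-j})\,x_0$ satisfy
\begin{equation}\label{e-cauchy}
d_D(q_j,q_{j+1})\leq3j^{-2}\quad\text{for all large $j$}.
\end{equation}
In particular, $D$ is neither Kobayashi complete nor Carath\'eodory complete.
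\end{theorem}

Apart from the degeneracy of the Levi form on one circle, this $X$ satisfies all the hypotheses of~\cite{HHL}. Fix a smooth $S^1$-invariant volume form on $X$. For $p\in\mathbb Z$, let $S_p$ be the orthogonal projection of $L^2(X)$ onto the space $H^0_{b,p}(X)$ of CR functions with $u(e^{i\theta}x)=e^{ip\theta}u(x)$. For $\tau\in C^\infty_0(]0,+\infty[)$, put
\begin{equation}\label{e-szego}
S_{k,\tau}=\sum_{p\in\mathbb Z}\tau\Big(\frac pk\Big)S_p ,
\end{equation}
and let $S_{k,\tau}(y,x)$ be the kernel of this operator.

\begin{theorem}\label{t-szego}
Let $X$ and $x_0$ be as in Theorem~\ref{t-example}. For every $\tau\in C^\infty_0(]0,+\infty[)$ there is a constant $C>0$ such that, for all large $k$ and all smooth CR functions $u$ on $X$,
\begin{equation}\label{e-szego1}
\abs{(S_{k,\tau}u)(x_0)}\leq\frac{C}{(\log k)^2}\sup_X\abs u ,
\end{equation}
and
\begin{equation}\label{e-szego2}
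\abs{S_{k,\tau}(x_0,x_0)}\leq\frac{C}{(\log k)^2}\sup_{y\in X}\abs{S_{k,\tau}(y,x_0)}.
\end{equation}
\end{theorem}

Thus the Szeg\H{o} kernel does not peak on the diagonal at $x_0$, and no other CR functions of frequency comparable to $k$ can take its place.

The proof of Theorem~\ref{t-finite} constructs no holomorphic functions on $D$. For a holomorphic disc $f$ in $D$, we regard the Fourier coefficients of $\rho(f(re^{i\theta}))$ as functions of the radius $r$. Pseudoconvexity makes them small for real $r$. Finite type lets us replace $\rho$ by a Taylor polynomial, so that they extend to complex $r$, and the two-constants theorem then bounds their derivatives. We use Cho's estimate~\cite{Cho92} and a computation of Diederich and Forn{\ae}ss~\cite{DF77}.

For Theorem~\ref{t-example}, the closest earlier work is that of Forn{\ae}ss and Lee~\cite{FL09}. They used a singular curve to build a smooth pseudoconvex domain in $\C^3$ on which the Kobayashi metric in the normal direction is $o(1/\delta)$ along a sequence of points. We take from them the idea of using a function which is holomorphic only on the normalization of a curve. Chains of discs with summable lengths go back to the non-smooth examples cited above. The new point is that a nodal curve can be placed at \emph{every} dyadic scale of $\delta$ while the boundary stays $C^\infty$.

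We do not decide whether the logarithm in \eqref{e-finite} is needed, nor whether smooth pseudoconvex domains of infinite type in $\C^2$ are complete.

\section{Preliminaries}\label{s-prelim}

\subsection{Some standard notations}
The unit disc in $\C$ is $\Delta$, and $\abs{\,\cdot\,}$ is the Euclidean norm. The open ball with center $q$ and radius $r$ is $B(q,r)$, and $B(r)=B(0,r)$. We abbreviate plurisubharmonic to psh. The letters $c,C$ stand for positive constants which may change from line to line. The function $\delta$ is comparable on $D$ to the distance to $X$.

\begin{definition}[\cite{DA82}]
A point $x\in X$ is of finite D'Angelo type if the ratio of vanishing orders ${\rm ord}_0(\rho\circ\gamma)/{\rm ord}_0(\gamma-x)$ is bounded as $\gamma$ runs over the non-constant holomorphic germs $(\C,0)\to(\C^{n+1},x)$.
\end{definition}

Pseudoconvexity will be used in the following form: there is $C_0>0$ with
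\begin{equation}\label{e-levi}
\mathcal L_z(v)\geq-C_0\big(\delta(z)\abs v^2+\abs{\pr\rho_z(v)}\abs v\big),\quad\forall z\in D,\ \forall v\in\C^{n+1}.
\end{equation}
This is trivial for $z$ in a compact subset of $D$. For $z$ near $X$, let $z'\in X$ be a nearest point and write $v=v'+v''$, where $v'$ is the orthogonal projection of $v$ to $T^{1,0}_{z'}X$. Then $\abs{v''}\leq C(\abs{\pr\rho_z(v)}+\delta(z)\abs v)$ and $\mathcal L_{z'}(v')\geq0$, which gives \eqref{e-levi}.

\subsection{The Kobayashi metric}
The facts in this paragraph can be found in~\cite{JP13}. By definition,
\[
F_D(q,v)=\inf\set{\lambda^{-1};\ \lambda>0,\ f:\Delta\to D\text{ holomorphic},\ f(0)=q,\ f'(0)=\lambda v}.
\]
The distance $d_D(q,q')$ is the infimum of the $F_D$-lengths of piecewise $C^1$ paths from $q$ to $q'$, and $D$ is Kobayashi complete if $(D,d_D)$ is a complete metric space. Holomorphic maps do not increase $F$ or $d$, one has $d_\Delta(0,\zeta)=\artanh\abs\zeta$, and $d_D$ dominates the Carath\'eodory distance. In particular,
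\begin{equation}\label{e-lip}
\abs{u(q)-u(q')}\leq d_D(q,q')\sup_D\abs u
\end{equation}
for every bounded holomorphic function $u$ on $D$. By the Schwarz lemma, every holomorphic map $f:\Delta\to D$ satisfies
\begin{equation}\label{e-schwarz}
\abs{f(\zeta)-f(0)}\leq\abs\zeta\diam D .
\end{equation}
Hence
\begin{equation}\label{e-trivial}
F_D(q,v)\geq\frac{\abs v}{\diam D},
\end{equation}
and $d_D$ induces the usual topology of $D$.

The finite type hypothesis enters only through the following theorem, which rests on Catlin's weight functions~\cite{Ca87}.

\begin{theorem}[Cho~\cite{Cho92}]\label{t-cho}
Let $x\in X$ be of finite D'Angelo type. There are a neighborhood $U_0$ of $x$ and constants $c>0$, $0<\epsilon_0\leq1$ such that $F_D(q,v)\geq c\,\delta(q)^{-\epsilon_0}\abs v$ for all $q\in D\cap U_0$ and $v\in\C^{n+1}$.
\end{theorem}

\section{Estimates for the defining function along holomorphic discs}\label{s-discs}

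This section is devoted to the proof of

\begin{theorem}\label{t-disc}
Let $x\in X$ be of finite D'Angelo type. There are a neighborhood $U$ of $x$ and a constant $C>0$ such that every holomorphic map $f:\Delta\to D$ with $q=f(0)\in U$ satisfies
\[
\abs{\pr\rho_q(f'(0))}\leq C\delta(q)\abs{\log\delta(q)},\qquad
\abs{\mathcal L_q(f'(0))}\leq C\delta(q)\abs{\log\delta(q)}^2 .
\]
\end{theorem}

\subsection{Circular means}
The first lemma is the local construction of Diederich and Forn{\ae}ss~\cite{DF77}. We include the proof because we need to know how the radius depends on the exponent. Put $C_1=(C_0+2)^2$, with $C_0$ as in \eqref{e-levi}.

\begin{lemma}\label{l-mean}
Let $\frac12\leq\eta<1$ and $0<r<1$. Let $f:\Delta\to D$ be holomorphic, $q=f(0)$, and suppose that $f(\zeta)\in B(q,(1-\eta)/C_1)$ for $\abs\zeta\leq r$. Then
\[
\frac1{2\pi}\int_0^{2\pi}\delta(f(re^{i\theta}))\,d\theta\leq e\,\delta(q)^\eta .
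\]
\end{lemma}

\begin{proof}
Put $L=C_1/(1-\eta)$ and $V(z)=-\eta\log\delta(z)+L\abs{z-q}^2$ on $D\cap B(q,1/L)$. Fix $z$ in this set and $v\in\C^{n+1}$, and let $b=\abs{\pr\rho_z(v)}/\delta(z)$. By \eqref{e-levi}, the complex Hessian of $V$ at $z$ in the direction $v$ is at least
\[
\eta b^2-C_0b\abs v+(L-C_0)\abs v^2 .
\]
Moreover $\abs{\pr V_z(v)}\leq\eta b+\abs v$. So the complex Hessian of $-e^{-V}$ is at least $e^{-V}$ times
\[
\eta(1-\eta)b^2-(C_0+2)b\abs v+(L-C_0-1)\abs v^2 .
\]
This is non-negative, since $4\eta(1-\eta)(L-C_0-1)\geq2C_1-C_0-1\geq(C_0+2)^2$. Hence $e^{-V}\circ f$ is superharmonic near $\set{\abs\zeta\leq r}$, and its value at $0$ is $\delta(q)^\eta$. It remains to note that $e^{-V}\geq\delta^\eta/e\geq\delta/e$ on $D\cap B(q,1/L)$.
\end{proof}

\begin{lemma}\label{l-local}
Let $x\in X$ be of finite D'Angelo type. There are a neighborhood $U$ of $x$ and constants $0<r_0\leq\frac14$, $\epsilon>0$, $C>0$ such that every holomorphic map $f:\Delta\to D$ with $q=f(0)\in U$ satisfies
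\begin{gather}
\abs{f(\zeta)-q}\leq C\delta(q)^\epsilon\quad\text{for }\abs\zeta\leq r_0,\label{e-small}\\
\frac1{2\pi}\int_0^{2\pi}\delta(f(re^{i\theta}))\,d\theta\leq e^2\delta(q)\quad\text{for }0\leq r\leq r_0 .\label{e-mean}
\end{gather}
\end{lemma}

\begin{proof}
Let $U_0$ and $\epsilon_0$ be as in Theorem~\ref{t-cho}. By \eqref{e-schwarz}, we can choose $U$ and $r_0$, independently of $f$, so that $f(\zeta)\in U_0\cap B(q,1/(2C_1))$ for $\abs\zeta\leq2r_0$. For these $\zeta$ we have $F_D(f(\zeta),f'(\zeta))\leq(1-\abs\zeta^2)^{-1}\leq2$, and therefore $\abs{f'(\zeta)}\leq C\delta(f(\zeta))^{\epsilon_0}$. Jensen's inequality and Lemma~\ref{l-mean} with $\eta=\frac12$ give
\[
\frac1{2\pi}\int_0^{2\pi}\abs{f'(2r_0e^{i\theta})}d\theta\leq C\delta(q)^{\epsilon_0/2}.
\]
Cauchy's formula now yields \eqref{e-small} with $\epsilon=\epsilon_0/2$.

Shrink $U$ so that $C\delta(q)^\epsilon<1/(C_1\abs{\log\delta(q)})$ for all $q\in D\cap U$. By \eqref{e-small}, Lemma~\ref{l-mean} then applies with $\eta=1-1/\abs{\log\delta(q)}$ and any $r\leq r_0$. For this exponent $\delta(q)^\eta=e\,\delta(q)$, and we get \eqref{e-mean}.
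\end{proof}

\subsection{Complexification of the radius}
We need a classical consequence of the two-constants theorem.

\begin{lemma}\label{l-two}
Let $0<t\leq e^{-2}$. Let $g$ be holomorphic on $\Delta$, with $\abs g\leq1$ on $\Delta$ and $\abs g\leq t$ on $]-1,1[$. Then $\abs{g^{(l)}(0)}\leq e^2\,l!\,t\abs{\log t}^l$ for all $l\in\N$.
\end{lemma}

\begin{proof}
In the upper half disc, the harmonic measure of the semicircle is $\omega(\zeta)=\frac2\pi\arg\frac{1+\zeta}{1-\zeta}$, and $\omega(\zeta)\leq2\abs\zeta$ for $\abs\zeta\leq\frac12$. The maximum principle for $\log\abs g$ gives $\abs g\leq t^{1-\omega}$ on the half disc. The lower half disc is treated in the same way. Hence $\abs{g(\zeta)}\leq e^2t$ for $\abs\zeta\leq1/\abs{\log t}$, and Cauchy's estimates finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-disc}]
Take $U$, $r_0$ and $\epsilon$ from Lemma~\ref{l-local}, and fix an integer $M\geq\max\set{2,1/\epsilon}$. Let $Q(z,\ol z)$ be the Taylor polynomial of $\rho$ of degree $M$ at $q$. Its coefficients are bounded independently of $q$. By \eqref{e-small},
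\begin{equation}\label{e-taylor}
\abs{\rho(f(\zeta))-Q\big(f(\zeta),\ol{f(\zeta)}\big)}\leq C\delta(q)\quad\text{for }\abs\zeta\leq r_0 .
\end{equation}
The function $H(\zeta,\zeta')=Q\big(f(\zeta),\ol{f(\ol{\zeta'})}\big)$ is holomorphic on $\Delta\times\Delta$. Since $D$ is bounded, $H$ is bounded independently of $f$. For $m=0,1$, put
\[
g_m(\lambda)=\frac1{2\pi}\int_0^{2\pi}H(r_0\lambda e^{i\theta},r_0\lambda e^{-i\theta})\,e^{-im\theta}d\theta,\quad\lambda\in\Delta .
\]
Then $g_m$ is holomorphic and $\abs{g_m}\leq C$ on $\Delta$. For real $\lambda$, the two arguments of $H$ are conjugate to each other, so \eqref{e-mean} and \eqref{e-taylor} give $\abs{g_m(\lambda)}\leq C\delta(q)$. Applying Lemma~\ref{l-two} to $g_m/C$ with $t=\delta(q)$, we find
\[
\abs{g_1'(0)}\leq C\delta(q)\abs{\log\delta(q)},\qquad\abs{g_0''(0)}\leq C\delta(q)\abs{\log\delta(q)}^2 .
\]
Finally, $Q$ and $\rho$ have the same $2$-jet at $q$, so
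\[
g_1'(0)=r_0\frac{\pr H}{\pr\zeta}(0,0)=r_0\,\pr\rho_q(f'(0)),\qquad
g_0''(0)=2r_0^2\frac{\pr^2H}{\pr\zeta\pr\zeta'}(0,0)=2r_0^2\,\mathcal L_q(f'(0)).\qedhere
\]
\end{proof}

\section{Plurisubharmonic functions adapted to nodal curves}\label{s-nodal}

In this section we work in $\C^2$ with coordinates $z=(z_1,z_2)$. For large $j\in\N$, put $s_j=e^{-\sqrt j}$ and
\begin{equation}\label{e-gamma}
\gamma_j(\zeta)=s_j(\zeta^2-1)\big(1,\ j^{-1}+j^{-30}\zeta\big),\qquad
Z_j=\gamma_j\big(\set{\abs\zeta\leq j^2}\big).
\end{equation}
The curve $Z_j$ has a node at the origin, because $\gamma_j(1)=\gamma_j(-1)=0$, and
\begin{equation}\label{e-size}
Z_j\subset B(2j^4s_j).
\end{equation}
Our aim is

\begin{theorem}\label{t-block}
There is $j_0\in\N$ such that for every $j\geq j_0$ there is a smooth psh function $\varphi_j$ on $\C^2$ with the following properties.
\begin{itemize}
\item[(i)] $\norm{\varphi_j}_{C^l(B(2))}\leq C_l\,j^{25}\exp(l\,j^{2/3})$ for every $l\geq0$, with $C_l$ independent of $j$.
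\item[(ii)] $\varphi_j(0)=0$, and $\varphi_j=0$ on $Z_i$ for every $i\neq j$ with $s_i\leq js_j$.
\item[(iii)] $\varphi_j(\gamma_j(\zeta))\leq\re\zeta+\frac{11}4$ for $\abs\zeta\leq j^2$.
\end{itemize}
\end{theorem}

Property (iii) will produce the $j$-th disc of the chain, and (ii) keeps $\varphi_j$ from disturbing the other discs. The subexponential bound (i) makes $\sum2^{-j}\varphi_j$ smooth.

Until the end of the section, $j$ is fixed, and all inequalities are asserted for $j$ larger than an absolute constant.

\subsection{A neighborhood of the curves}
Put
\[
r=j^{-30}s_j,\qquad R=j^6s_j,\qquad\varepsilon=\exp(-j^{2/3}).
\]
Note that $\varepsilon/r$ tends to zero faster than any power of $1/j$. Let
\[
I=\set{i\in\N;\ j^{-40}\leq s_i/s_j\leq j}=\set{i\in\N;\ -\log j\leq\sqrt i-\sqrt j\leq40\log j},
\]
and let $m$ be the number of elements of $I$. Then
\begin{equation}\label{e-count}
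I\subset[j/2,2j],\qquad\sqrt j\leq m\leq100\sqrt j\log j .
\end{equation}
For $i\in I$, define $\ell_i(z)=z_2-z_1/i$, $\zeta_i(z)=i^{30}\ell_i(z)/z_1$, and the polynomial
\begin{equation}\label{e-poly}
P_i=\ell_i^2-i^{-60}z_1^2\Big(1+\frac{z_1}{s_i}\Big)=i^{-60}z_1^2\Big(\zeta_i^2-1-\frac{z_1}{s_i}\Big).
\end{equation}
We have $\zeta_i(\gamma_i(\zeta))=\zeta$ for $\zeta\neq\pm1$, and $P_i=0$ on $Z_i$. Consider the open sets
\[
\Gamma_i=\set{z;\ \abs{\ell_i(z)}<j^{-3}\abs z},\qquad
W_i=\set{z\in B(3R);\ z_1\neq0,\ \abs{\zeta_i^2-1-\frac{z_1}{s_i}}<\frac1{10}},
\]
and let $N_i$ be the closed $\varepsilon$-neighborhood of $Z_i$.

\begin{lemma}\label{l-cones}
The cones $\Gamma_i$, $i\in I$, are pairwise disjoint. For every $i\in I$:
\begin{itemize}
\item[(a)] $\abs{z_1}\geq\abs z/2$ on $\Gamma_i$;
\item[(b)] $\abs{P_i-\ell_i^2}\leq j^{-13}\abs z^2$ and $\abs{P_i}\leq2\abs z^2$ on $B(3R)$;
\item[(c)] $\abs{\zeta_i}\leq3j^{23}$ on $W_i$, and $W_i\subset\Gamma_i$;
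\item[(d)] $N_i\subset B(R)$ and $N_i\setminus B(r)\subset\Gamma_i$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\Gamma_i$ we have $\abs{z_2}\leq(2j^{-1}+j^{-3})\abs z$, which gives (a). If $z\in\Gamma_i\cap\Gamma_{i'}$ with $i\neq i'$, then
\[
\frac{\abs z}{8j^2}\leq\abs{z_1}\abs{\frac1i-\frac1{i'}}=\abs{\ell_i(z)-\ell_{i'}(z)}<2j^{-3}\abs z,
\]
which is impossible.

On $B(3R)$ we have $\abs{1+z_1/s_i}\leq4j^{46}$. Together with \eqref{e-count} and \eqref{e-poly}, this proves (b) and the bound for $\zeta_i$ in (c). It follows that $\abs{\ell_i}=i^{-30}\abs{\zeta_i}\abs{z_1}\leq j^{-6}\abs z$ on $W_i$, so $W_i\subset\Gamma_i$.

By \eqref{e-size}, $Z_i\subset B(32j^5s_j)$, whence $N_i\subset B(R)$. Since $Z_i\setminus\set0\subset W_i$, a point $z\in N_i$ satisfies $\abs{\ell_i(z)}\leq j^{-6}(\abs z+\varepsilon)+2\varepsilon$. If $\abs z\geq r$, this is less than $j^{-3}\abs z$.
\end{proof}

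Define a continuous psh function on $\C^2$ by
\begin{equation}\label{e-G}
G(z)=\max\set{\frac1m\sum_{i\in I}\log\frac{\abs{P_i(z)}}{j^{-7}r^2},\ \ \log\frac{\abs z}{3R},\ \ -1},
\end{equation}
and put $W=B(r)\cup\bigcup_{i\in I}W_i$.

\begin{lemma}\label{l-G}
We have $\set{G<0}\subset W$. Moreover, $G=-1$ on $B(j^{-4}r)$ and on $N_i$ for every $i\in I$, and $\abs G\leq C\sqrt j$ on $B(3)$.
\end{lemma}

\begin{proof}
Outside $B(3R)$ we have $G\geq0$. Let $z\in B(3R)\setminus W$, so that $\abs z\geq r$. If $z\notin\Gamma_i$, then $\abs{P_i(z)}\geq\frac12j^{-6}r^2$ by Lemma~\ref{l-cones}(b). There is at most one $i$ with $z\in\Gamma_i$. For this index, $z\notin W_i$, so \eqref{e-poly} and Lemma~\ref{l-cones}(a) give $\abs{P_i(z)}\geq i^{-60}r^2/40\geq j^{-61}r^2$. By \eqref{e-count},
\[
\prod_{i\in I}\abs{P_i(z)}^{1/m}\geq\tfrac12\,j^{-6-61/m}r^2\geq j^{-7}r^2 .
\]
Thus $G(z)\geq0$, which proves the first assertion.

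The second entry in \eqref{e-G} is less than $-1$ on $B(R)$. On $B(j^{-4}r)$ we have $\abs{P_i}\leq2j^{-8}r^2$ for all $i\in I$, so the first entry is less than $-1$ there as well.

Next, all the $P_i$ are bounded by $18R^2$ on $B(3R)$. Since $P_i$ vanishes on $Z_i$, Cauchy's estimate gives $\abs{P_i}\leq18R^2\cdot\varepsilon/R$ on $N_i$. Hence on $N_i$ the first entry in \eqref{e-G} is at most
\[
\log(18j^{79})+\frac1m\log\frac\varepsilon R\leq\log(18j^{79})-\frac{j^{2/3}-j^{1/2}}{100\sqrt j\log j}<-1 .
\]
The last assertion holds because $\abs{\log r}$, $\abs{\log R}$ and $\abs{\log s_i}$, $i\in I$, are $O(\sqrt j)$.
\end{proof}

\subsection{Construction of $\varphi_j$}
On $W_j$, consider the pluriharmonic function
\[
w_0=\re\zeta_j+2+\frac{\log(\abs{z_1}/s_j)}{8\log j}.
\]
By the definition of $W_j$,
\begin{equation}\label{e-threehalves}
\abs{\zeta_j}<\tfrac32\quad\text{on }W_j\cap\set{\abs{z_1}\leq s_j}.
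\end{equation}
Therefore
\begin{equation}\label{e-signs}
w_0>\tfrac12\ \text{ on }W_j\cap\set{\abs{z_1}=s_j},\qquad
w_0<\tfrac72-\tfrac{30}8<0\ \text{ on }W_j\cap B(r).
\end{equation}
Define $w$ on $W$ by
\[
w=\begin{cases}
w_0&\text{on }W_j\cap\set{\abs{z_1}>s_j},\\
\max\set{w_0,0}&\text{on }W_j\cap\set{\abs{z_1}\leq s_j},\\
0&\text{on }B(r)\text{ and on }W_i,\ i\in I\setminus\set j .
\end{cases}
\]
The sets $W_i$ are pairwise disjoint, so \eqref{e-signs} shows that $w$ is well defined, continuous and psh on $W$. By Lemma~\ref{l-cones}(c), $\abs w<\frac12j^{24}$.

\begin{proof}[Proof of Theorem~\ref{t-block}]
Using the inclusion $\set{G<0}\subset W$, put
\[
\Phi=\begin{cases}
\max\set{w,\ j^{24}(2G+1)}&\text{on }\set{G<0},\\
j^{24}(2G+1)&\text{on }\set{G>-\frac14}.
\end{cases}
\]
The two formulas agree on the overlap of these open sets, so $\Phi$ is a continuous psh function on $\C^2$. By Lemma~\ref{l-G}, $\abs\Phi\leq j^{25}$ on $B(3)$, and
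\begin{equation}\label{e-Phi}
\Phi=w\quad\text{on }B(j^{-4}r)\cup\bigcup_{i\in I}N_i\ \subset W .
\end{equation}
Fix a non-negative function $\chi\in C^\infty_0(B(1))$ with integral one, independent of $j$. Let $\varphi_j$ be the convolution of $\Phi$ with $\varepsilon^{-4}\chi(\cdot/\varepsilon)$. Then $\varphi_j$ is smooth and psh, and (i) holds.

We turn to (ii). By \eqref{e-Phi}, $\varphi_j=0$ on $B(j^{-5}r)$. The first index $i$ with $s_i<j^{-40}s_j$ lies between $j$ and $2j$, and $i^4s_i$ is decreasing for $i\geq j$. So for all $i$ with $s_i<j^{-40}s_j$, \eqref{e-size} gives
\[
Z_i\subset B(32j^{-36}s_j)\subset B(j^{-5}r).
\]
The other indices in (ii) belong to $I\setminus\set j$. For these, $N_i\setminus B(r)\subset\Gamma_i$ does not meet $W_j$. Hence $\Phi=w=0$ on $N_i$, and $\varphi_j=0$ on $Z_i$.

For (iii), let $\abs\zeta\leq j^2$ and $\abs{z-\gamma_j(\zeta)}\leq\varepsilon$. By \eqref{e-Phi}, it is enough to show that $w(z)\leq\re\zeta+\frac{11}4$. If $\abs z<r$, then $w(z)=0$ and $\abs{\zeta^2-1}\leq2j^{-30}$, so the inequality holds. If $\abs z\geq r$, then $z\in W\cap\Gamma_j$, and so $z\in W_j$ and $\abs{z_1}\geq r/2$. Consequently
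\[
\abs{\zeta_j(z)-\zeta}\leq4j^{30}\varepsilon/r<\tfrac18 .
\]
Since $\abs{z_1}\leq j^5s_j$, we get $w_0(z)\leq\re\zeta+\frac18+2+\frac58=\re\zeta+\frac{11}4$. When $\abs{z_1}\leq s_j$, the right hand side is also positive, by \eqref{e-threehalves}. This proves (iii).
\end{proof}

\section{Proofs of Theorems~\ref{t-finite}--\ref{t-szego}}\label{s-proofs}

\begin{proof}[Proof of Theorem~\ref{t-finite}]
Let $U$ be as in Theorem~\ref{t-disc}. If $f(0)=q\in U$ and $f'(0)=\lambda v$ with $\lambda>0$, that theorem gives
\[
\lambda\left(\frac{\abs{\pr\rho_q(v)}}{\delta(q)}+\frac{\abs{\mathcal L_q(v)}^{1/2}}{\delta(q)^{1/2}}\right)\leq C\abs{\log\delta(q)},
\]
and \eqref{e-finite} follows. Put $\Lambda=\log\abs{\log\delta}$. The derivative of $\rho$ in the direction $v$ is $2\re\pr\rho_q(v)$, so \eqref{e-finite} implies
\begin{equation}\label{e-Lambda}
\abs{d\Lambda_q(v)}\leq CF_D(q,v),\quad\forall q\in D\cap U,\ \forall v\in\C^{n+1}.
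\end{equation}

Suppose that a $d_D$-Cauchy sequence $(q_\nu)$ converges to $x$. For large $\nu,\nu'$, the points $q_\nu$ and $q_{\nu'}$ are joined by a path of small $F_D$-length. By \eqref{e-trivial}, this path stays in $U$. By \eqref{e-Lambda}, the sequence $\Lambda(q_\nu)$ is bounded, which contradicts $\delta(q_\nu)\to0$.

If every point of $X$ is of finite type, then \eqref{e-Lambda} holds near $X$ by compactness, and on the rest of $D$ by \eqref{e-trivial}. Integrating along paths, we obtain \eqref{e-dist}. So $d_D$-bounded sets are relatively compact in $D$, and $D$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-smooth}]
Choose $\eta\in[\frac12,1[$ and an integer $M\geq2$ with $\eta(1-\frac1M)\geq a$. By \eqref{e-schwarz}, there is $r_0\in\,]0,\frac12]$ such that Lemma~\ref{l-mean} applies to every holomorphic map $f:\Delta\to D$ and every $r\leq r_0$. Let $q=f(0)$ and
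\[
g(r)=\frac1{2\pi}\int_0^{2\pi}\rho(f(re^{i\theta}))\,e^{-i\theta}d\theta,\quad r\in[-r_0,r_0].
\]
Then $\abs g\leq e\,\delta(q)^\eta$ and $g'(0)=\pr\rho_q(f'(0))$. By Cauchy's estimates for $f$, the derivative $g^{(M)}$ is bounded independently of $f$. For $0<h\leq r_0$, the Taylor polynomial of $g$ of degree $M-1$ at $0$ is thus bounded by $C(\delta(q)^\eta+h^M)$ on $[-h,h]$. All norms on the polynomials of degree less than $M$ are equivalent, so rescaling to $[-1,1]$ gives
\[
\abs{g'(0)}\leq Ch^{-1}\big(\delta(q)^\eta+h^M\big).
\]
Taking $h=r_0\delta(q)^{\eta/M}$, we get $\abs{\pr\rho_q(f'(0))}\leq C\delta(q)^a$, as required.
\end{proof}

We now come to the example. Let $n\geq2$, and regard $\gamma_j$ as a map into $\C^2\times\set0\subset\C^n$.

\begin{proposition}\label{p-weight}
There is a smooth psh function $\psi$ on $\C^n$, strictly psh on $\C^n\setminus\set0$, such that $\psi(0)=0$,
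\[
\psi(z)=\tfrac12\log(1+\abs z^2)-\tfrac14\quad\text{for }\abs z\geq1,
\]
and, for all large $j$,
\begin{equation}\label{e-inside}
\psi(\gamma_j(\zeta))<2^{-j}(\re\zeta+3)\quad\text{for }\abs\zeta\leq j^2 .
\end{equation}
\end{proposition}

\begin{proof}
With $\varphi_j$ as in Theorem~\ref{t-block}, put
\[
\varphi(z)=\sum_{j\geq j_0}2^{-j}\varphi_j(z_1,z_2)+10^{-3}\int_0^{\abs z^2}e^{-1/t}dt,\quad\abs z<2 .
\]
By property (i), the series converges in $C^l$ for every $l$. The last term is smooth and psh, and it is strictly psh for $z\neq0$. So $\varphi$ has these properties too, and $\varphi(0)=0$. Increasing $j_0$, we may assume that $\abs\varphi<10^{-2}$.

Consider $\varphi$ on $Z_j$. By property (ii), a function $\varphi_i$ with $i\neq j$ vanishes on $Z_j$ unless $s_j>is_i$. In that case $\sqrt i-\sqrt j>1$, and so $i>j+\sqrt j$. By property (i), these terms contribute at most
\[
C\sum_{i>j+\sqrt j}2^{-i}i^{25}=o(2^{-j}).
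\]
By \eqref{e-size}, the integral contributes at most $\exp\big(-e^{2\sqrt j}/(4j^8)\big)=o(2^{-j})$. In view of property (iii), $\varphi$ satisfies \eqref{e-inside} for all large $j$.

Let $\psi_0=\frac12\log(1+\abs z^2)-\frac14$. We have $\psi_0<-0.13$ for $\abs z\leq\frac12$ and $\psi_0>0.09$ for $\abs z\geq1$. Take a smooth convex function $\beta$ on $\mathbb R$ with $\beta(t)=\abs t$ for $\abs t\geq10^{-2}$, and form the regularized maximum
\[
\psi=\frac{\varphi+\psi_0}2+\beta\Big(\frac{\varphi-\psi_0}2\Big),\quad\abs z<2 .
\]
Since $\abs{\beta'}\leq1$ and $\beta''\geq0$, the complex Hessian of $\psi$ dominates a convex combination of those of $\varphi$ and $\psi_0$. Moreover $\psi=\varphi$ for $\abs z\leq\frac12$, and $\psi=\psi_0$ for $1\leq\abs z<2$. We extend $\psi$ to $\C^n$ by $\psi_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-example}]
Write $y=(y_0,y')\in\C\times\C^n$. With $\psi$ as in Proposition~\ref{p-weight}, put
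\[
h(y)=\abs{y_0}\,e^{\psi(y'/y_0)}\ \text{ if }y_0\neq0,\qquad h(y)=e^{-1/4}\abs y\ \text{ if }\abs{y'}\geq\abs{y_0}.
\]
The two formulas agree where both apply. On $\C^{n+1}\setminus\set0$, the function $h$ is smooth and positive, and $\log h$ is psh. Also $h(\lambda y)=\abs\lambda h(y)$ for $\lambda\in\C$. Hence $D=\set{h<1}$ is a bounded pseudoconvex complete circular domain. Euler's identity gives $\sum y_l\,\pr h/\pr y_l=\frac12$ on $X=\set{h=1}$, so $X$ is smooth and the circle action is transversal.

By transversality, the projection $X\to\C\mathbb P^n$ maps $T^{1,0}X$ isomorphically to the holomorphic tangent space at each point. Over the chart $y_0\neq0$, it identifies the Levi form with the complex Hessian of $\psi$, up to a positive factor. Near $y_0=0$, $X$ is a piece of a sphere. Thus $X$ is strongly pseudoconvex outside the orbit of the point $x_0=(1,0)$, which lies on $X$ because $\psi(0)=0$.

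For large $j$, consider the holomorphic map
\[
f_j(\zeta)=\exp\big(-2^{-j}(\zeta+3)\big)\,\big(1,\gamma_j(\zeta)\big),\quad\abs\zeta<j^2 .
\]
By \eqref{e-inside},
\[
\log h(f_j(\zeta))=-2^{-j}(\re\zeta+3)+\psi(\gamma_j(\zeta))<0,
\]
so $f_j$ takes its values in $D$. Since $\gamma_j(\pm1)=0$, we have $f_j(1)=q_j$ and $f_j(-1)=q_{j+1}$. Therefore
\[
d_D(q_j,q_{j+1})\leq2\artanh(j^{-2})\leq3j^{-2}.
\]
Thus $(q_j)$ is a Cauchy sequence for the Kobayashi distance, and hence for the Carath\'eodory distance. It converges in $\C^{n+1}$ to $x_0\notin D$. Both distances dominate a multiple of the Euclidean one, so the sequence has no limit in $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-szego}]
By the Hartogs--Bochner theorem, $u$ extends to a function which is holomorphic on $D$ and continuous on $\ol D$. Let $u=\sum_{p\geq0}u_p$ be its expansion in homogeneous polynomials. Since the volume form is $S^1$-invariant, $S_pu=u_p|_X$.

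Given a large $k$, choose $j$ with $2^j\leq k<2^{j+1}$, and let $b=2^{1-j}k\in[2,4]$. Put
\[
g(\theta)=u(e^{i\theta}q_{j+1})-u(e^{i\theta}q_j)=\sum_{p\geq0}\big(e^{-bp/k}-e^{-2bp/k}\big)u_p(x_0)\,e^{ip\theta}.
\]
Rotations preserve $d_D$, so \eqref{e-cauchy} and \eqref{e-lip} give $\abs g\leq3j^{-2}\sup_X\abs u$. Let
\[
\sigma(t)=\frac{\tau(t)}{e^{-bt}-e^{-2bt}},\qquad K(\theta)=\sum_{p>0}\sigma\Big(\frac pk\Big)e^{-ip\theta}.
\]
The function $\sigma$ has fixed compact support in $]0,+\infty[$, and its $C^2$ norm is bounded independently of $k$. The trivial bound and two summations by parts give $\abs{K(\theta)}\leq C\min\set{k,\ k^{-1}\theta^{-2}}$ for $\abs\theta\leq\pi$. So the $L^1$ norm of $K$ is bounded independently of $k$. Since
\[
(S_{k,\tau}u)(x_0)=\frac1{2\pi}\int_{-\pi}^\pi g(\theta)K(\theta)\,d\theta,
\]
we obtain \eqref{e-szego1}.

Finally, take $\tau_1\in C^\infty_0(]0,+\infty[)$ equal to $1$ on the support of $\tau$. The polynomial $u=S_{k,\tau}(\cdot,x_0)$ satisfies $S_{k,\tau_1}u=u$, so \eqref{e-szego1} for $\tau_1$ gives \eqref{e-szego2}.
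\end{proof}

\end{document}
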